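# The Domain Structure Does Not Determine a Vacuum Black Hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every sufficiently large dimension $D$ there are two non-isometric, stationary, asymptotically flat vacuum black holes with the same mass, angular momenta and domain structure. Both have a connected spherical horizon and $[(D-1)/2]$ commuting rotational Killing vector fields. This disproves Harmark's uniqueness conjecture. We first show that two families of solutions of the large $D$ effective equation cross in the phase diagram. We then lift the crossing to exact solutions of the Einstein equations, using elliptic estimates whose constants do not depend on the dimension.

## 1 Introduction and summary

In four dimensions a stationary vacuum black hole is fixed by its mass and angular momentum. The black ring [2] showed that this fails in five dimensions, but there the missing information is known: with two rotational symmetries, the charges and the rod structure [3] determine the solution [4]. Harmark [1] generalized the rod structure to the *domain structure* and conjectured that it plays the same role in every dimension. The domain structure has since been extended to a non-zero cosmological constant [5], and there is an existence and uniqueness theory for Kaluza–Klein solutions with $D-2$ commuting Killing vector fields [6]. For asymptotically flat black holes in $D\ge6$ the conjecture has, to our knowledge, remained open.

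The closest test comes from the bumpy black holes proposed in [7] and found numerically in $D=6,7$ [8, 9]. They can share their mass, angular momentum and horizon topology with a Myers–Perry black hole [10]. This does not contradict the conjecture, because the domain structure also records the angular velocity of the horizon.

In this paper we construct, for all large $D$, two different black holes that agree in all of these data. One has a ring-shaped bulge on its horizon. The other has a central bulge surrounded by a ring-shaped one.

Our starting point is the formal large $D$ expansion. In it the near-horizon geometry is a two-dimensional cigar [11], and a stationary horizon is a hypersurface of flat space obeying a soap film equation [12, 13, 14]. For a single spin this reduces to an ordinary differential equation [15]. Its ring-like and Saturn-like solutions were found perturbatively and numerically by Licht, Luna and Suzuki [16]. We use these works as a guide and prove what we need. The Einstein–DeTurck formulation is that of [17], and moving a hypersurface to cancel a cokernel is a standard idea in gluing problems [18].

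The paper is organized as follows. Section 2 states the conjecture and our theorem. In Section 3 we prove that the ring-like and Saturn-like families cross. In Section 4 we reduce the Einstein equations to an exact equation for a hypersurface. In Section 5 we solve it for both black holes and match their charges, and in Section 6 we compare their domain structures. Section 7 discusses what remains open.

## 2 The uniqueness conjecture

Consider a stationary vacuum space-time with $N=[(D-1)/2]$ commuting rotational Killing vector fields. Assume the orthogonality condition, meaning that the orbits of $\mathbb R\times U(1)^N$ admit orthogonal submanifolds. Let $G_{ij}$ be the metric on the Killing vector fields and put $\mathcal R=|\det G_{ij}|^{1/2}$.

The set $B=\{\mathcal R=0\}$ in the orbit space splits into *domains*. On each of them one Killing vector field, the *direction*, has zero norm. The canonical coordinates of [1] consist of $\mathcal R$ and functions that are constant along its gradient lines. The function $\mathcal R$ is harmonic on the orbit space, and the canonical volume form of $B$ is the flux of $\nabla\mathcal R$. Two solutions have the *same domain structure* if a volume preserving diffeomorphism of $B$ maps each domain onto a domain with the same direction.

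Conjecture 7.1 of [1] concerns regular, asymptotically flat solutions of this kind with a connected horizon and connected $B$. It asserts that two of them coincide if they have the same mass, angular momenta and domain structure.

The horizon domain has direction $\partial_t+\sum\Omega_i\partial_{\phi_i}$. Evaluating the flux shows that its volume is $\kappa A_H/(2\pi)^N$, where $\kappa$ is the surface gravity and $A_H$ the area. By the Smarr relation
$$(D-3)M=(D-2)\Big(\frac{\kappa A_H}{8\pi}+\sum_i\Omega_iJ_i\Big),\tag{2.1}$$
this volume is determined by $M$, $J_i$ and $\Omega_i$.

**Theorem 2.1.** *There is a $D_0$ such that for every $D\ge D_0$ there exist two non-isometric, smooth, asymptotically flat vacuum black hole exteriors with the following properties.*

1. *Each is invariant under $\mathbb R\times U(1)\times O(D-3)$ and obeys the orthogonality condition. Each has a bifurcate Killing horizon with cross-section $S^{D-2}$, and $B$ is connected.*
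2. *They have the same mass, angular momenta and horizon angular velocities.*
3. *They have the same domain structure.*

*In particular, the conjecture is false in these dimensions.*

Throughout we put $m=D-4$. We write points of $\mathbb R^{m+3}=\mathbb R^2\times\mathbb R^{m+1}$ as $X=(\rho,\phi;\mathbf z)$, with $z=|\mathbf z|$ and $r=\rho/\sqrt m$. The black holes rotate only in the first plane, with angular velocity $\Omega_H=\Omega/m$.

## 3 Ring and Saturn profiles

In this section we study the equation that governs the horizon for $m\to\infty$,
$$P''+\frac{P'}r+\frac12P'^2+P+\frac12\Omega^2r^2=0,\qquad P'(0)=0.\tag{3.1}$$

### 3.1 The shooting problem

Write $\Omega^2=vw$ with $0<v\le\frac14$ and $w=1-v$, and put $r_0=v^{-1/2}$. The substitution $P=2v-\frac12vr^2+2\log\psi$ gives
$$\psi''+\Big(\frac1r-vr\Big)\psi'+\psi\log\psi=0,\qquad\psi(0)=a>0.\tag{3.2}$$
The values $a=1$ and $a=e^{1-2v}$ give the two Myers–Perry solutions $P=2v-\frac12vr^2$ and $P=2w-\frac12wr^2$. The energy
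$$E=\tfrac12\psi'^2+U(\psi),\qquad U(\psi)=\tfrac14\psi^2(2\log\psi-1),$$
obeys $E'=(vr-1/r)\psi'^2$.

For $a\ne1$ we follow $\psi$ until it reaches zero. This can only happen with non-zero slope, because $\int_0 d\psi/(\psi|\log\psi|^{1/2})$ diverges. Let $n$ be the number of critical points of $\psi$ in $r>0$. They are non-degenerate, with minima below $1$ and maxima above $1$.

**Definition 3.1.** A *profile* is a solution that is positive for all $r$ and eventually decreases to zero. A *ring* is a profile with $a<1$ and $n=1$. A *Saturn* is a profile with $1<a\le e^{1-2v}$ and $n=2$.

**Lemma 3.2.** *If $n$ is finite, then $\psi$ reaches zero or is a profile. For a profile with last critical point $R$, the function $u=-\psi'/\psi$ increases for $r>\max(R,2)$. Moreover $P'/r\to-w$, uniformly on compact sets of profiles.*

**Proof:** Suppose that $\psi$ stays positive and is eventually monotone. The function $j=re^{-vr^2/2}\psi'$ obeys $j'=-re^{-vr^2/2}\psi\log\psi$. We exclude all cases except a profile.

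- Suppose $\psi$ increases and exceeds $1$. Then $j$ is positive and decreasing, so $\log\psi=O(r^2)$. Integrating $j'$ to infinity gives $\psi'\ge\psi\log\psi/(vr)$, so $\log\psi\ge cr^{1/v}$, a contradiction.
- If $\psi$ increases and stays below $1$, or decreases and stays above $1$, then $|j|$ increases. This is impossible for bounded $\psi$.
- If $\psi$ decreases to a limit in $(0,1)$, integrating $j'$ gives $-\psi'\ge c/r$, which is also impossible.

For a profile we have
$$u'=u^2+(vr-1/r)u+\log\psi,\qquad(ru')'=(2u+vr)\,ru'-(w-r^{-2})\,ru.$$
If $u'\le0$ at some $r>\max(R,2)$, then $ru'$ decreases from there on and $u$ reaches zero. If $u'\ge1$ at some $r>\max(R,r_0)$, then $u''\ge uu'$ from there on and $u$ blows up. Hence $0<u'<1$ for large $r$. For $\sigma=-r^{-2}\log\psi>0$ the first equation now gives
$$r\sigma'=\tfrac12\big(\sqrt{v^2+4\sigma}-v\big)-2\sigma+O(r^{-2}),$$
with a positive remainder. Thus $\sigma\to(1-2v)/4$ and $u/r\to(1-2v)/2$, which is the claim. $\square$

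**Lemma 3.3.** *Let $v\ge v_0>0$. A solution close to a profile with $n=i$ either has $n=i$, or has $n=i+2$ and reaches zero. A solution with small $a$ has $n=1$ and reaches zero.*

**Proof:** In the first case, an additional critical point is a minimum at large $r$ with $\psi$ small. In the second case, $\psi$ increases and is still small at large $r$. In both cases $\psi$ then rises from $\frac12$ to $1$ at $r>r_0+1$, starting with $E\ge-o(1)$. It gains a definite amount of energy on the way, so $E>0$ from then on. This excludes further minima. It also excludes a profile, for which $E$ increases to zero. $\square$

Define $F(a,v)$ as follows. Its modulus is the distance from $(a,v)$ to the set of rings if $a<1$, and to the set of Saturns if $a>1$, truncated at $1$. Its sign is positive if $n>1$ (for $a<1$) or $n>2$ (for $a>1$), and negative otherwise.

By the two lemmas the sign is locally constant away from the rings and Saturns. Hence $F$ is continuous and vanishes exactly on them. Lemma 3.3 shows that $F<0$ for small $a$ and for $a=e^{1-2v}$.

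For $a\to1$, the function $(\psi-1)/(a-1)$ tends to the Kummer function $M(-\frac1{2v},1,\frac12vr^2)$, which has $\lceil\frac1{2v}\rceil-1$ critical points in $r>0$. Therefore, locally uniformly in $v$,
$$F>0\ \text{ for }a\to1^-,\ v<\tfrac14,\qquad F>0\ \text{ for }a\to1^+,\ v<\tfrac16.\tag{3.3}$$

### 3.2 The angular momentum

Let $\langle\cdot\rangle$ be the average with respect to $e^Pr\,dr$, and put $y=\Omega^2\langle r^2\rangle$. This will be the limit of $8\pi m\,\Omega_HJ/(\kappa A_H)$.

Let $R$ be the position of the last maximum of $\psi$. Let $r_-$ be the position of the minimum, with $r_-=0$ for a ring. On $[r_-,\infty)$ we have $E<0$, since $E$ starts negative, decreases while $r<r_0$, and then increases to zero. Hence
$$\log\psi<\tfrac12,\qquad|\psi'|\le\psi\,(\tfrac12-\log\psi)^{1/2}\qquad\text{for }r\ge r_-.\tag{3.4}$$

**Lemma 3.4.**

1. *Every ring has $y<2w$.*
2. *There is no Saturn with $v=\frac14$. Along Saturns with $v\ge v_0$ and $a\to1$, we have $\limsup v\le\frac16$ and $y-2w\to0$.*
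3. *For $v\to0$, rings have $y=1+o(\sqrt v)$, while Saturns have $y\le1-c\sqrt v$ with $c>0$.*

**Proof:** (1) Differentiate (3.1), multiply by $e^Pr^2$ and integrate. This gives $\langle P'^2\rangle=2-y$. Since $\langle rP'\rangle=-2$, the Cauchy–Schwarz inequality gives $y(2-y)\ge4vw$, with equality only for quadratic $P$. So $2v<y<2w$.

(2) We have $T\psi'=(w+\log\psi)\psi'$, where $T=-\partial_r^2-(1/r-vr)\partial_r+r^{-2}$. The spectrum of $T$ in $L^2(e^{-vr^2/2}r\,dr)$ is $v,3v,5v,\dots$. The restrictions of $\psi'$ to its three nodal intervals span a three-dimensional test space. For $v=\frac14$ we have $\log\psi<\frac12$ for all $r>0$, so min-max gives $5v<w+\frac12$, which is false.

For $a\to1$, the function $(\log\psi)_+$ is bounded and tends to zero locally. Since $T$ has compact resolvent, min-max gives $5v\le w+o(1)$. Dominated convergence gives $y-2w\to0$.

(3) We pass to subsequences freely. For $v=0$, a solution of (3.2) that has a minimum stays bounded away from zero, because its energy is negative and decreasing. A non-constant solution bounded away from zero oscillates infinitely often, by Sturm comparison. For $a\to1$ the linearization tends to the Bessel function $J_0$, which also oscillates. Since $n\le2$, it follows that rings have $a\to0$, while Saturns converge locally to a solution that decreases to zero. In both cases $\psi(r_-)\to0$ and $R\to\infty$.

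On $[r_-,\infty)$ the function $\psi$ rises and falls once. Thus $\int\psi'^2$ is bounded and $\int\psi'^2/r\to0$. Together with
$$\int_{r_-}^\infty\Big(vr-\frac1r\Big)\psi'^2\,dr=-U(\psi(r_-)),\tag{3.5}$$
this shows that $E\to0$ uniformly on $[r_-,\infty)$ and that $\int vr\psi'^2\to0$. Hence $vR\to0$, and $\psi(R+t)\to e^{1/2-t^2/4}$ locally.

To the right of $R$, the monotonicity of $u$ gives uniform exponential decay. To the left of $R$, where $\psi<e^{-3}$, we apply the maximum principle with the barriers $e^{\pm r}$, or $\cosh r$ for a ring. The result is
$$\psi\le Ce^{-|r-R|/2}\ \text{ on }[r_-,\infty),\qquad\psi\le Ce^{-r/2}\ \text{ on }[0,r_-].$$
So the right side of (3.5) is exponentially small in $R$. Expand the left side around $R$, using (3.4) and the symmetry of the limit. This gives $vR-1/R=o(v+R^{-2})$, that is, $R=r_0+o(1)$.

The measure is $e^{2v}re^{-vr^2/2}\psi^2dr$. Its part on $r\ge r_-$ has mass $(c_1+o(1))r_0$, and on it the mean of $r^2$ is $r_0^2+o(r_0)$. This proves the claim for rings. A Saturn has an additional part on $r\le r_-$, whose mass tends to some $c_2>0$ and whose second moment is bounded. Hence $y=1-(c_2/c_1)\sqrt v+o(\sqrt v)$. $\square$

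### 3.3 The crossing

Lemma 3.4 says that Saturns have larger $y$ than rings near $a=1$, and smaller $y$ for small $v$. We put this in a form that survives perturbation.

**Proposition 3.5.** *There is a continuous map $p\mapsto(a_1,a_2,v)$ on the cube $[-1,1]^3$, with $a_1<1<a_2$ and $0<v<\frac14$, with the following properties. Let $F_i=F(a_i,v)$ and $\mathcal Z=\{F_1=F_2=0\}$. Then:*

- *$p_iF_i>0$ on the faces $p_i=\pm1$, for $i=1,2$;*
- *$p_3(y_2-y_1)>0$ at the points of $\mathcal Z$ with $p_3=\pm1$.*

**Proof:** By Lemma 3.4(3), choose $v_0<\frac16$ such that $y_2<y_1$ for every ring and Saturn with $v=v_0$. By Lemma 3.4(2), the Saturns with $v\ge\frac15$ form a compact set that misses $v=\frac14$. Choose $v_1\in(\frac15,\frac14)$ such that there is no Saturn with $v=v_1$.

For $v\in[v_0,v_1]$, all rings lie in an interval $a_-<a<a_+$ with $F<0$ at $a_-$ and $F>0$ at $a_+$. Let $p_1$ parametrize this interval. By compactness, $2w-y\ge c>0$ on these rings.

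Fix $v_0'\in(v_0,\frac16)$. Choose $\eta>0$ so small that on the line $a=1+\eta$ we have $F>0$ for $v\in[v_0,v_0']$, and $2w-y<c$ for all Saturns. Map the square of $(p_2,p_3)$ homeomorphically onto the region $1+\eta\le a\le e^{1-2v}$, $v_0\le v\le v_1$, as follows.

- The side $p_3=-1$ goes to $v=v_0$.
- The sides $p_2=1$ and $p_3=1$ go to the parts $v\le v_0'$ and $v\ge v_0'$ of the line $a=1+\eta$.
- The side $p_2=-1$ goes to the rest of the boundary. This arc is connected, contains no Saturn, and contains points with $F<0$. $\square$

Fix a small number $\delta$. By Lemma 3.2, for every large $L$ there is a neighborhood $\mathcal U$ of $\mathcal Z$ on which both solutions exist up to $r=L+2$ and obey
$$|P'/r+w|<\delta,\qquad|2(P-1)/r^2+w|<\delta\qquad\text{on }[L-3,L+2].\tag{3.6}$$
On $\mathcal U$ they have one and two critical points, respectively, in $(0,L+2]$.

**Lemma 3.6.** *Let $P$ be one of these solutions. Let $P_\infty$ solve the differential equation in (3.1) on $[L,\infty)$, with $P_\infty(L)=P(L)$ and $|P_\infty'/r+w|\le\delta$. Then $d=P'(L)-P_\infty'(L)$ has the same sign as $F$, and vanishes exactly when $F$ does.*

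**Proof:** If $d=0$, then $P=P_\infty$ is a ring or a Saturn. Otherwise put $\mu=r(P-P_\infty)'/(P-P_\infty)$, which starts at $+\infty$. It obeys
$$r\mu'=-\mu^2+r^2(\beta\mu-1),\qquad\beta=-\frac{P'+P_\infty'}{2r}.$$
While $\psi$ decreases we have $\beta\ge(1-\delta)/2$. So for large $L$ we get $\mu\ge3$, and $|P-P_\infty|$ grows at least like $r^3$.

If $d>0$, then $\psi$ can neither reach zero nor keep decreasing. It has another critical point, so $F>0$. If $d<0$, then $\psi$ keeps decreasing, and by Lemma 3.2 it is not a profile. So $F<0$. $\square$

## 4 Space-times from hypersurfaces

In this section we associate a metric to a hypersurface $\Sigma\subset\mathbb R^{m+3}$, and we find one scalar equation on $\Sigma$ that makes it Ricci-flat.

### 4.1 The approximate metric

Let $\Sigma$ be smooth, closed, star-shaped and invariant under $O(2)\times O(m+1)$. Denote its outward normal by $\nu$, its second fundamental form by $A$, and put $H=\operatorname{tr}A$. For $\Omega\le\frac12$ let
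$$\gamma=(1-\Omega_H^2\rho^2)^{-1/2},\qquad\lambda=\gamma|_\Sigma.$$
All norms of tensors are Hilbert–Schmidt norms.

**Definition 4.1.** The pair $(\Sigma,\Omega)$ is *$K$-admissible* if:

- $m/2\le X\cdot\nu\le|X|\le2m$ and $\Omega_H\rho\le\frac23$ on $\Sigma$;
- the principal curvatures, $|H-\lambda|$ and $|\nabla^jA|$ for $1\le j\le5$ are at most $K/m$.

Below, $c$ and $C$ are absolute constants, $m$ is large depending on $K$, and $o(1)$ refers to $m\to\infty$ at fixed $K$. The $m$ equal principal curvatures are $\nu_z/z=\lambda/m+O(K/m^2)$. Hence $|A|^2=(\lambda^2+o(1))/m$.

Let $s$ be the distance from $\Sigma$, and $\sigma_s$ the metric on the parallel hypersurfaces. Extend $\lambda$ constantly along the normals and put
$$x=\lambda s,\qquad Z=\chi_0e^{-x},\qquad f=1-Z,$$
where $\chi_0$ is a unit-width cutoff at $x=30\log m$. With $t=-i\tau$ and a co-rotating angle $\phi$, define
$$g_0=f\gamma^{-2}(d\tau-i\varpi)^2+\frac{ds^2}f+\sigma_s+(\gamma^2-1)\rho^2d\phi^2,\qquad\varpi=\gamma^2\Omega_H\rho^2d\phi.\tag{4.1}$$
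Where $Z=0$ this is flat space in rotating coordinates, and we continue it as such to infinity.

Let $\bar g$ be the real metric obtained by dropping $\varpi$. Use $ds=dx/\lambda-x\,d\lambda/\lambda^2$ and $\gamma=\lambda$ at $s=0$. The first two terms of $\bar g$ then become $\lambda^{-2}$ times the cigar $dx^2/f+f\,d\tau^2$, plus smooth terms proportional to $d\gamma$. So if $\tau$ has period $4\pi$, then $g_0$ is a smooth complex metric on $\mathbb R^2\times\Sigma$, with $\kappa=\frac12$.

We consider tensors that are invariant under $\partial_\tau$, $\partial_\phi$, $O(m+1)$ and the reflection $(\tau,\phi)\to(-\tau,-\phi)$. Their $\tau\phi$ component is imaginary and the others are real.

For $x\le20\log m$ we identify $d\tau-i\varpi$ with $d\tau$ and measure tensors with $\bar g$. By the Koszul formula, the connections of $g_0$ and $\bar g$ on such tensors differ by a smooth term linear in $d\varpi=O(1/m)$. For $x\ge10\log m$ we use non-rotating Cartesian components instead. On the overlap the two frames differ by a bounded boost with derivatives $O(1/m)$.

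Let $g_c$ be the restriction of $\bar g$ to the cigar plane, and put $h_c=\frac12\langle h,g_c\rangle$. The cigar has Gauss curvature $\lambda^2Z/2$. The rest of the Riemann tensor is $o(1)$, and so are $\nabla g_c$ and $\Delta g_c$, since all of these are controlled by $A$, $\nabla A$ and $d\gamma$. On invariant functions,
$$\bar\Delta=\lambda^2\mathcal D+\Delta_\Sigma+o(1),\qquad\mathcal D=f\partial_x^2+\partial_x,\tag{4.2}$$
where the remainder is a second order operator with coefficients of norm $o(1)$.

#### Weighted norms

Let $\ell$ be the function homogeneous of degree one that equals $1$ on $\Sigma$, and put
$$W=\chi_0e^{-3x/4}+m^{-10}\ell^{-m/10}.$$
We have $\mathcal De^{-\theta x}\le-\theta(1-\theta)e^{-\theta x}$ for $0<\theta<1$. Near $\Sigma$ we have $\ell^{-m/10}=e^{-\theta x+o(1)}$ with $c\le\theta\le\frac15$. Further out, the level sets of $\ell$ have mean curvature $H/\ell$, and the same computation applies. The error from $\chi_0$ is dominated by the second term of $W$. Hence
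$$\Delta W\le-cW/\ell^2.\tag{4.3}$$
Let $\|h\|_j=\sum_{i\le j}\sup\ell^i|\nabla^ih|/W$. Let $\|\cdot\|_\alpha$, with $\alpha=\frac12$, be the Hölder norm obtained by real interpolation between $\|\cdot\|_0$ and $\|\cdot\|_1$. Put
$$\|h\|=\|h\|_2+\|\ell^2\nabla^2h\|_\alpha,\qquad\|\Psi\|_*=\|\ell^2\Psi\|_\alpha.$$

**Lemma 4.2.** *We have $-2\operatorname{Ric}(g_0)=\lambda(H-\lambda)Zg_c+\mathcal E$ with $\|\mathcal E\|_*\le C/m$. Where $\rho=O(\sqrt m)$, we have $\mathcal E_c=-xZ/m+o(1/m)W$.*

**Proof:** First omit all terms that contain $d\varpi$ or a derivative of $\gamma$ or $\lambda$. The Gauss and Codazzi equations, together with $\partial_sA_s=-A_s^2$, then give
$$-2\operatorname{Ric}=\lambda(H_s-\lambda)Zg_c-2Z\big((H_s-\lambda)A_s-A_s^2\big).$$
Here $H_s=H-s|A|^2+o(1/m)$, and the last term has norm $o(1/m)W$.

The omitted terms are smooth at $s=0$. They vanish when $Z$ vanishes identically, so they are bounded by $Z$ times a polynomial in $x$. The dimension enters them only through $m\nu_z/z=\lambda+o(1)$. Indeed, a factor $m/z$ multiplies either $\partial_sz=\nu_z$ or a tangential derivative of a function of $\rho$, which is proportional to $\nu_z$.

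The terms linear in $d\varpi$ are $O(1/m)$. They are odd under $\tau\to-\tau$, so they only have a $\tau\phi$ component. All other terms are $O((1+\rho)/m^2)$. The same bounds hold after one differentiation, and the cutoff contributes $O(m^{-30})$. $\square$

### 4.2 The linearized equations

Let $\chi_1$ be a unit-width cutoff at $x=8\log m$, and define a function on $\Sigma$ by
$$q=\int_0^\infty\chi_1h_c\,dx.$$
Let $S$ be a linear operator on invariant functions on $\Sigma$ with $S1=1$ and
$$\|Su-u\|_{C^\alpha}\le\varepsilon\|u\|_{C^2}.\tag{4.4}$$
Here $\varepsilon$ is a small absolute constant. In the region $z\ge m/2$ we require (4.4) also locally, with the right side taken over a unit neighborhood. Define
$$\mathcal Lh=\Delta h+2\operatorname{Rm}(h)-\lambda S(\lambda q)Zg_c,$$
using the connection and curvature of $g_0$.

**Lemma 4.3.** *The operator $\mathcal L$ is invertible, and $\|h\|\le C\|\mathcal Lh\|_*$. The same estimate holds for the rough Laplacian on invariant one-forms.*

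**Proof:** By (4.4) we may take $S$ to be the identity. Cutting $h$ off between $x=10\log m$ and $x=20\log m$ costs $o(1)\|h\|$, so we can work in the two frames separately. Put $\mathsf e=\|\mathcal Lh\|_*+o(1)\|h\|$.

The cigar curvature acts with a positive sign only on the trace $h_c$. Kato's inequality and the barrier (4.3) therefore give
$$\|h\|_0\le C\big(\mathsf e+\sup Z|h_c|/W+\sup|q|\big).\tag{4.5}$$
By (4.2), the function $u=\chi_1h_c$ obeys
$$(\mathcal D+Z)u+\lambda^{-2}\Delta_\Sigma u-Zq=\Psi,\qquad\int_0^\infty\Psi^2e^xdx\le C\mathsf e^2.\tag{4.6}$$
The commutator with $\chi_1$ contributes only $O(m^{-2})\|h\|$ in this norm.

The operator $\mathcal D+e^{-x}$ is symmetric on $L^2(e^xdx)$ and annihilates the unit vector $e^{-x}$. With $b=e^{-x}$ and $u=b\tilde u$, the squared norm is $\int_0^1\tilde u^2db$ and the quadratic form is $-\int_0^1b^2(1-b)(\partial_b\tilde u)^2db$. By Hardy's inequality, zero is a simple isolated eigenvalue.

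Now $q$ is the component of $u$ along $e^{-x}$. So the form of $u\mapsto-(\mathcal D+Z)u+Zq$ is bounded below by $c\|u\|^2_{L^2}$. Pair (4.6) with $u$ at a point of $\Sigma$ where $\|u\|_{L^2}$ is largest. There $\Delta_\Sigma\|u\|^2_{L^2}\le0$, and we obtain $\|u\|_{L^2}\le C\mathsf e$.

This bounds $q$. For any $\eta>0$ it also gives $Z|h_c|/W\le\eta\|h\|_1+C_\eta\mathsf e$, by interpolation in $x$ where $x$ is bounded and by the smallness of $Z$ elsewhere. Inserting this in (4.5) and applying Lemma A.1 proves the estimate. For one-forms, (4.3) and Lemma A.1 suffice.

For fixed $m$, the operator $\mathcal L$ is a compact perturbation of a real rough Laplacian that is flat near infinity. That Laplacian is invertible, because the decay rate $m/10$ lies in $(0,m+1)$. So $\mathcal L$ has index zero and is invertible. $\square$

### 4.3 The Einstein equations

For $g=g_0+h$, let $\xi^k=g^{ij}(\Gamma^k_{ij}(g)-\Gamma^k_{ij}(g_0))$ be the DeTurck vector field.

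**Proposition 4.4.** *For admissible $(\Sigma,\Omega)$ there is a unique small solution $h$ of*
$$-2\operatorname{Ric}(g)+L_\xi g=\lambda\big(H-\lambda+S(\lambda q)\big)Zg_c.\tag{4.7}$$
*It obeys $\|h\|\le C/m$ and depends continuously on $(\Sigma,\Omega,S)$. We have $mq\to-1$ uniformly on every region $\rho=O(\sqrt m)$. If*
$$H-\lambda=-S(\lambda q),\tag{4.8}$$
*then $g$ is Ricci-flat.*

**Proof:** By Lemma 4.2, equation (4.7) reads $\mathcal Lh=-\mathcal E-\mathcal Q(h)$. Here $\mathcal Q$ consists of terms of the types $\operatorname{Ric}*h$, $\operatorname{Rm}*h*h$, $h*\nabla^2h$ and $\nabla h*\nabla h$, with coefficients depending on $g^{-1}$ [19, Lemma 2.1]. Every contraction in these terms joins two different factors. It is therefore bounded by the product of their norms, with no factor of $m$. Hence
$$\|\mathcal Q(h)-\mathcal Q(h')\|_*\le C\big(\|h\|+\|h'\|+o(1)\big)\|h-h'\|.$$
The contraction principle gives $h$, and elliptic regularity makes it smooth. At fixed $m$, continuity follows from uniqueness and compactness.

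Integrate the $h_c$ equation against $\chi_1dx$. Where $\rho=O(\sqrt m)$, Lemma 4.2 gives
$$\Delta_\Sigma q-Sq=(1+o(1))/m.$$
Take a limit around any sequence of points in this region. The operator $\Delta_\Sigma$ tends to the Laplacian of $\mathbb R^2$. The function $mq+1$ subconverges to some $\tilde q$ with bounded $C^{2,\alpha}$ norm. By (4.4), $\|\Delta\tilde q-\tilde q\|_{C^\alpha}\le\varepsilon\|\tilde q\|_{C^2}$, which forces $\tilde q=0$.

If (4.8) holds, the Bianchi identity gives $\Delta_g\xi+\operatorname{Ric}(\xi)=0$ with $\operatorname{Ric}=\frac12L_\xi g$. This operator differs from the rough Laplacian of $g_0$ by $O(\sqrt m\,\|h\|)=o(1)$, since each term contains at most one trace of a derivative of $h$. Lemma 4.3 gives $\xi=0$. $\square$

#### The Lorentzian metric

Setting $\tau=it$ turns $g$ into a real Lorentzian metric in which $t$ is a time function. The reflection symmetry gives the orthogonality condition.

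Near $s=0$, the metric is a smooth $U(1)$-invariant tensor on $\mathbb R^2\times\Sigma$. It therefore continues to a smooth metric with a bifurcate Killing horizon, with $\kappa=\frac12$ and angular velocity $\Omega_H$. At infinity the coordinates are harmonic and $h=O(|X|^{-m/10})$. Iterating the quadratic equation for $h$ improves this to the standard falloff $|X|^{-(m+1)}$.

On the horizon, $g_0$ has area element $\gamma\,d\sigma_0$ and normal connection $\kappa\varpi$. The correction $h$ changes the area element by a factor $1+O(m^{-1/2})$. It changes the normal connection, evaluated on $\partial_\phi$, by $O((1+\rho)/m)$. The Komar integral thus gives
$$A_H=(1+o(1))\int_\Sigma\gamma,\qquad\frac{8\pi J}\kappa=\int_\Sigma\gamma\Big((1+o(1))\gamma^2\Omega_H\rho^2+O\Big(\frac{1+\rho}m\Big)\Big).\tag{4.9}$$
The other angular momenta vanish by symmetry. We put $\hat y=8\pi m\,\Omega_HJ/(\kappa A_H)$, and we define it by the same horizon integrals when (4.8) fails.

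## 5 Construction of the two black holes

In this section we solve (4.8) for two hypersurfaces at once. We first prescribe its right side, and then apply a fixed point theorem.

### 5.1 Hypersurfaces with prescribed forcing

We describe $\Sigma$ by $z^2=m^2+2m(P(r)-1)$. Put
$$V=-P'/r,\qquad Q=z/\nu_z=(z^2+\rho^2V^2)^{1/2}.$$
In the outer region $r\ge L-3$ we use the coordinate
$$\vartheta=m\arccos\big(\sqrt{m+z^2}/m\big).$$
When $V$ and $(m^2-z^2)/\rho^2$ are close to $w$, its derivative along arc length is comparable to $z/\sqrt{m+z^2}$.

A radial function $u(\mathbf z)$ obeys $|\partial_zu|\le z|\nabla^2u|/\sqrt m$. Hence $|du/d\vartheta|\le C\|u\|_{C^2}$ up to and including the rim $z=0$. By Proposition 4.4 there is thus an absolute constant $K_0$ that bounds $m\lambda q$ and its Lipschitz constants, both in $\rho$ for $r\le L+2$ and in $\vartheta$ for $r\ge L-3$.

We choose the constants in this order: $\delta$ small, $L$ large depending on $K_0$, a further constant $\delta_1$ small, then $K$ large, and finally $m$ large.

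A *forcing* is a pair $e=(e_1(\rho),e_2(\vartheta))$ on the intervals $0\le\rho\le3L\sqrt m$ and $0\le\vartheta\le\pi m/2$. Both functions are bounded by $K_0$ and have Lipschitz constant at most $K_0$. We also require $|e_i-1|\le\delta_1$ for $\rho,\vartheta\le3L\sqrt m$. The forcings form a compact convex set.

Mollify $e_1$ on the $\rho$-plane and $e_2$ on the $\vartheta$-line, at a small fixed scale. Join the results by a cutoff in $L-2\le r\le L-1$, and call the resulting function $\hat e$.

A function on $\Sigma$ defines a pair $(e_1,e_2)$ by restriction to the two regions and extension by constants. We let $S$ be this operation followed by $e\mapsto\hat e$. Then $Su-u$ is small in $C^0$ and bounded in $C^1$, relative to $\|u\|_{C^2}$. So (4.4) holds by interpolation.

We now solve
$$H=\lambda+\hat e/m.\tag{5.1}$$

#### The inner solution

With $b=z^2/Q^2$, equation (5.1) reads
$$bP''+\frac{P'}r+b-1+Q\Big(\lambda+\frac{\hat e}m\Big)-m=0.$$
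For bounded $r$ and $m\to\infty$, this is (3.1) with the additional term $\hat e-1$. For parameters in $\mathcal U$, slightly shrunk if necessary, let $P_{\rm in}$ be the regular solution on $[0,L+2]$ with $P_{\rm in}(0)=2v+2\log a$. It obeys (3.6) because $\delta_1$ is small.

#### The outer solution

**Lemma 5.1.** *There is a unique solution $P_{\rm out}$ of (5.1) on $r\ge L$ that has $P_{\rm out}(L)=P_{\rm in}(L)$, satisfies $|V-w|\le\delta$, and closes off smoothly at $z=0$.*

**Proof:** Write this part of $\Sigma$ as a graph $\rho(z)$ over $0\le z\le z_L$. Then $\rho\,d\rho=-z\,dz/V$ and $H=z^{-m}(z^m\nu_z)'+V/Q$. So (5.1) is equivalent to
$$\frac1{Q(z)}=\int_0^1t^m\Big(\lambda+\frac{\hat e}m-\frac VQ\Big)(tz)\,dt.\tag{5.2}$$
Given a measurable $V$ with $|V-w|\le\delta$, compute $\rho$, insert it on the right side, and call the result $1/\tilde Q$. Define $\tilde V$ by $\rho^2\tilde V^2=\tilde Q^2-z^2$.

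Since $d\lambda/dz=O(1/m)$, we get $\tilde Q=m/\lambda+O(1)$, with a constant that depends only on $K_0$. Hence $\tilde Q^2=m^2-\Omega^2\rho^2+O(m)$. By (3.6), the ratio $(m^2-z^2)/\rho^2$ is a mean of numbers in $[w-\delta,w+\delta]$. Since $\rho^2\ge mL^2$ and $w-\Omega^2=w^2$, we obtain
$$|\tilde V^2-w^2|\le\delta+O(L^{-2}).$$
As $w\ge\frac34$, this gives $|\tilde V-w|\le\delta$. The map $V\mapsto\tilde V$ is continuous and compact in $L^1$, so it has a fixed point. By (5.2) the corresponding graph is smooth, and its principal curvatures are $O(1/m)$ with a constant independent of $L$.

Suppose that $\rho_1$ and $\rho_2$ are solutions and that $t_*=\max\rho_2/\rho_1>1$. Then $t_*=1+O(\delta)$, and the maximum is attained at some $z<z_L$. At this point $H[t_*\rho_1]\le H[\rho_2]=\lambda(t_*\rho_1)+\hat e/m$. But for $1\le t\le t_*$,
$$t\frac d{dt}\big(H[t\rho_1]-\lambda(t\rho_1)\big)=\frac{\lambda^3\rho_1^2}{m^2}\big(w^2-\Omega^2+O(\delta)\big)+O(1/m).$$
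This is positive, because $w^2-\Omega^2\ge\frac38$ and $\rho_1^2\ge mL^2$. We have a contradiction. $\square$

By uniqueness and compactness, $P_{\rm out}$ depends continuously on the data. Join $P_{\rm in}$ to $P_{\rm out}$ by a cutoff in $L+1\le r\le L+2$. This defines $\Sigma$. If the defect
$$d=P_{\rm in}'(L)-P_{\rm out}'(L)$$
vanishes, the two solutions agree on the overlap, and (5.1) holds everywhere.

The hypersurface is $K$-admissible. The bounds on $X\cdot\nu$, $|X|$ and $\rho$ follow from $V=w+O(\delta)$. The derivative bounds follow by induction on the order:

- For $z\ge m/2$, differentiate (5.1) along arc length. Its coefficient $m/z$ is bounded there.
- For $z\le m/2$, differentiate (5.2) with respect to $\mathbf z$. Dilation by $t\le1$ does not increase derivatives, and all derivatives of $\sqrt{m+|\mathbf z|^2}$ have bounded norm. Hence $\nabla^j(1/Q)=O(m^{-2})$ for $j\ge1$. The $\mathbf z$-component of the normal is $\mathbf z/Q$, so $\nabla^jA=O(1/m)$.

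Finally, the area element of $\Sigma$ is proportional to $z^{m-1}Q\,r\,dr$, and $P\le C_L-cr^2$ with $C_L$ independent of $m$. We have $(z/m)^m\le e^{P-1}$, with equality in the limit. So dominated convergence applies to (4.9). If $P$ converges locally to a profile, then $\hat y\to y$. Also, the areas $A_H$ of any two of these horizons have bounded ratio.

### 5.2 Matching the charges

The unknowns are a point $p$ of the cube of Proposition 3.5, a number $\theta$ with $|\theta|\le m^{-1/2}$, and two forcings. For $p\in\mathcal U$, construct $\Sigma_1$ from $(a_1,v)$ and $\Sigma_2$ from $(a_2,v+\theta)$, and apply Proposition 4.4 to both. We obtain:

- the defects $d_1,d_2$ and the numbers $\hat y_1,\hat y_2$;
- two new forcings $e'$, given by the functions $-m\lambda q$;
- a new number $\theta'$, defined by requiring that the value of $\Omega$ at $v+\theta'$ is $\Omega_1(A_{H,1}/A_{H,2})^{1/(m+1)}$.

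By Proposition 4.4, the $e'$ are forcings for large $m$. We also have $\theta'=O(1/m)$.

Let $\chi$ be a continuous cutoff on the cube that equals $1$ near $\mathcal Z$ and is supported in $\mathcal U$. Put
$$\Phi_i=\chi d_i+(1-\chi)F_i\quad(i=1,2),\qquad\Phi_3=\chi\,(\hat y_2-\hat y_1).$$
Consider the map
$$p\mapsto\pi(p-\Phi),\qquad\theta\mapsto\chi\theta',\qquad e\mapsto\chi e'+1-\chi,$$
where $\pi$ is the nearest point projection onto the cube. It is a continuous self-map of a compact convex set, so Schauder's theorem gives a fixed point for every large $m$. At a fixed point, for each $i$,
$$\text{either}\quad\Phi_i=0,\qquad\text{or}\quad p_i=\pm1\ \text{ and }\ p_i\Phi_i\le0.\tag{5.3}$$

Take any sequence $m\to\infty$, and pass to a subsequence along which $p\to p_*$. The forcings tend to $1$ locally in $r$. If $p_*$ lies in the support of $\chi$, then $P_{\rm in}$ converges to the solution of (3.1), and $P_{\rm out}$ subconverges to a function $P_\infty$ as in Lemma 3.6. In every case, therefore, the limit of $\Phi_i$ has the same sign as $F_i(p_*)$ for $i=1,2$.

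By Proposition 3.5 and (5.3), $p_*$ lies on none of the faces $p_1=\pm1$, $p_2=\pm1$. So $\Phi_1=\Phi_2=0$ for large $m$, and $p_*\in\mathcal Z$. Thus $\chi=1$ and $d_1=d_2=0$. The two functions $P$ converge to a ring and a Saturn, so $\hat y_i\to y_i$. Using Proposition 3.5 and (5.3) again, we find that $p_*$ is not on a face $p_3=\pm1$. Hence $\hat y_1=\hat y_2$.

The sequence was arbitrary, so these conclusions hold for all large $m$. Since $e=e'$, equation (5.1) is now (4.8). We have obtained two vacuum black holes with $\kappa=\frac12$ and with equal values of $\hat y$ and of $\Omega_H^{m+1}A_H$.

By (2.1), $M$ is a fixed multiple of $\kappa A_H(1+\hat y/m)$. The scale invariant quantities $\Omega_H^{m+1}M$ and $\Omega_HJ/M$ therefore agree. Rescale one solution so that the masses are equal. Then $\Omega_H$ and $J$ are equal as well.

The two solutions are not isometric. An isometry acts at infinity as an orthogonal map preserving the non-zero angular momentum. It therefore preserves the $O(m+1)$ orbits and the axis $\rho=0$. Consider the orbit in which this axis meets the bifurcation surface. In units of $1/(2\kappa)$, its radius is
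$$m-1+2v+2\log a_i+o(1),$$
since $h$ changes it by $O(m^{-1/2})$. The two values differ, because $a_1\le a_+<1<a_2$.

This proves parts 1 and 2 of Theorem 2.1, apart from the connectedness of $B$, which we check next.

## 6 Domain structure of the two black holes

Let $z_j$, $2\le j\le N$, be complex coordinates on the rotation planes of $\mathbb R^{m+1}$. The orbit space is a manifold with corners, with boundary defining functions $x$, $\rho^2$ and $|z_j|^2$. Its faces are the domains, and their union $B$ is connected. The horizon domain is compact. Each of the other $N$ domains has one end and infinite volume.

We first check that the canonical coordinates exist globally. The function $\mathcal R^2$ is $x\rho^2\prod|z_j|^2$ times a smooth positive function. Hence $Y=\nabla\log\mathcal R$ is a smooth vector field on the orbit space, and it points transversally inward along every face.

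For $g_0$ we have $\mathcal R=\sqrt f\,\rho\prod|z_j|$. Since $(N-1)\nu_z/z=\lambda/2+o(1)$, this gives
$$Y(\ell)=\big(\tfrac12+o(1)\big)\lambda|\nabla\ell|/\ell>0,$$
where $|\nabla\ell|$ is the Euclidean norm. The correction $h$ only affects the $o(1)$ term. So every gradient line starts on $B$ and runs to infinity. The space of gradient lines is a smooth manifold, identified with $B$, and the flux of $\nabla\mathcal R$ is a smooth volume form on it.

The directions of the two solutions agree: they are $\partial_t+\Omega_H\partial_\phi$ and the $N$ rotations. By (2.1), the horizon domains have equal volume. Lemma B.1 now gives a volume preserving diffeomorphism between the two domain structures. This completes the proof of Theorem 2.1. $\square$

## 7 Discussion and outlook

We have shown that the mass, the angular momenta and the domain structure do not determine an asymptotically flat vacuum black hole. The failure occurs with a single spin and a spherical horizon, and with the same arrangement of domains as for the Myers–Perry solution. Thus the five-dimensional uniqueness theorem [4] does not extend to general $D$ in the form proposed in [1].

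Our compactness arguments give no explicit value of $D_0$, and we do not settle the conjecture in $D=6$ or $D=7$. For the singly spinning solutions of [8, 9], the test is whether two different solutions with the Myers–Perry arrangement of domains occupy the same point of the $(J,\Omega_H)$ plane at fixed mass.

The domain structure records the product $\kappa A_H$, but not its two factors. We have not shown that our two solutions have equal temperatures. Whether uniqueness is restored by adding $\kappa$ to the data remains open.

## Appendix A: Estimates independent of the dimension

The following proof uses the semigroup method for Schauder estimates in infinite dimensions [20].

**Lemma A.1.** *For invariant tensors on the space of Section 4, $\|h\|\le C(\|\Delta h\|_*+\|h\|_0)$.*

**Proof:** Let $u$ be a function on a Euclidean space with values in a Hilbert space, and let $T_t$ be the heat semigroup. The gradient $\nabla T_tu$ consists of $(2t)^{-1/2}$ times the inner products of $u$ with orthonormal Gaussian variables. Bessel's inequality therefore gives $|\nabla T_tu|\le(2t)^{-1/2}\sup|u|$ in every dimension. Iteration and interpolation give
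$$|\nabla^jT_tu|\le Ct^{-(j-\alpha)/2}\|u\|_{C^\alpha},\qquad j=1,2,3.$$
For $\mu\ge1$, write $u=\int_0^\infty e^{-\mu t}T_t(\mu-\Delta)u\,dt$ and split the integral at $t=\eta^2$. This writes $\nabla^2u$ as the sum of a term of size $\eta^\alpha$ in $C^0$ and a term of size $\eta^{\alpha-1}$ in $C^1$, for every $\eta\le1$. Hence
$$\|\nabla^2u\|_{C^\alpha}+\mu^{1/2}\|\nabla u\|_{C^\alpha}+\mu\|u\|_{C^\alpha}\le C\|(\mu-\Delta)u\|_{C^\alpha}.\tag{A.1}$$
For large $\mu$, this estimate absorbs bounded lower order coefficients. It also absorbs second order coefficients of small Hilbert–Schmidt norm.

We apply it to $h/W$ in three regions. Let $\eta$ be a small absolute constant.

- For $x\ge10\log m$, use Cartesian coordinates on dyadic shells in $\ell$, rescaled by $\ell$.
- Near the rim, where $z\le\eta m$, write $\Sigma$ as a graph over $\mathbf z$ and $\phi$. Localize to small discs in the cigar, and at scale $m$ in $z$. The cutoffs then have bounded gradient and Laplacian. The metric differs from a constant one by a small term of bounded rank, plus a term of norm $O(s|A|)=o(1)$. Traces over the sphere directions produce only $H$, $|A|^2$ and their derivatives, so the lower order coefficients are bounded.
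- For $z\ge\eta m/2$, reduce on the sphere $S^m$ and multiply the sphere component of $h$ by $\sqrt m$. This gives a system in four variables whose coefficients, including $m/z$, are bounded.

Taking the supremum over these charts, and interpolating $\|h\|_\alpha$ between $\|h\|_0$ and $\|h\|_1$, proves the lemma. $\square$

## Appendix B: Volume preserving diffeomorphisms

**Lemma B.1.** *There is a volume preserving diffeomorphism between the sets $B$ of the two solutions that maps each domain to the corresponding domain.*

**Proof:** Identify the two orbit spaces by a radial rescaling that preserves $\ell$. Every convex combination of the two vector fields $Y$ points inward along all faces and increases $\ell$. Extend these fields slightly beyond the faces.

Near a point where $j$ faces meet, consider the $j$ times at which a flow line crosses them. Their differences, together with coordinates along the edge, form a chart on the space of flow lines. In this chart the domains are the cones on which one of the times is largest. The charts depend smoothly on the convex combination. Patching the resulting local trivializations by a partition of unity gives a diffeomorphism that preserves the domains. If the charts are small, the patched flow moves points of $B$ at bounded speed and is complete.

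It remains to compare two volume forms on $B$. Suppose first that their difference has compact support and integrates to zero over each domain. Apply the radial homotopy operator in the conical normal coordinates to the edges and walls between the domains, in order of increasing dimension, and cut off each time. This reduces the difference to a form supported in the interiors of the domains, where the Poincaré lemma with compact supports applies. We obtain a compactly supported primitive whose pull-back to every wall vanishes. Moser's vector field [21] is then tangent to the walls, so his isotopy preserves the domains.

In general, the compact domain has the same volume for both forms. Every other domain has one end and infinite volume for both. The exhaustion argument of Greene and Shiohama [22], carried out with these domain preserving isotopies, reduces the problem to the compactly supported case. $\square$
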